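\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{The Gr\"unbaum--Kalai--Sarkaria and K\"uhnel inequalities for homology four-manifolds over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known sharp face number inequalities for homology manifolds rest largely on Lefschetz theorems whose proofs need the links to be spheres modulo two. This hypothesis matters: Adiprasito and Hakavuori have embedded the van Kampen--Flores $3$-complex in a rational homology $6$-sphere. We show that dimension four behaves differently. If a $2$-complex $K$ embeds piecewise linearly in a closed homology $4$-manifold $M$ over any field, then $f_2(K)\le 4f_1(K)+10\beta_2(M;\Q)$. If $K$ is the complete $2$-complex on $n$ vertices, then $\binom{n-4}{3}\le 10\beta_2(M;\Q)$. Thus the four-dimensional Gr\"unbaum--Kalai--Sarkaria and K\"uhnel inequalities hold over every field. As an application, the second generalized lower bound inequality for spheres holds over every field up to an absolute constant: every homology sphere of dimension at least five has $h_2\le 8h_3$.

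The proof uses no Lefschetz theorem. It counts the dimension of a variety of piecewise flat metrics, and applies the Schl\"afli formula on algebraic curves in this variety.
\end{abstract}

\section{Introduction and results.}

Simplicial complexes are finite, and $f_i(K)$ is the number of $i$-dimensional faces of $K$. Let $\F$ be a field. A \emph{closed $\F$-homology $d$-manifold} is a connected $d$-dimensional complex in which the link of each non-empty face $\sigma$ has the $\F$-homology of the sphere of dimension $d-\#\sigma$. It is \emph{$\F$-orientable} if its top Betti number over $\F$ is $1$, and it is an \emph{$\F$-homology sphere} if it has the $\F$-homology of $S^d$.

By the universal coefficient theorem, a homology manifold (or sphere) over any field is also one over $\Q$, and $\beta_i(M;\Q)\le\beta_i(M;\F)$. So $\Q$ gives the largest class. When no field is named, the field is $\Q$. This class includes the underlying spaces of closed orientable orbifolds, and compact complex surfaces with rational singularities. The vertex links of a homology $4$-manifold may carry any amount of $2$-torsion.

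Bagchi \cite{Ba} conjectured that, for every field $\F$, a closed $\F$-homology $d$-manifold $M$ satisfies
\begin{equation}\label{glbc}
g_{\ell+1}(M)\ \ge\ \binom{d+2}{\ell+1}\sum_{i=1}^{\ell}(-1)^{\ell-i}\beta_i(M;\F),\qquad 1\le \ell\le \tfrac{d-1}{2}.
\end{equation}
Here $g_j=h_j-h_{j-1}$, and $\sum_j h_jt^j=\sum_i f_{i-1}t^i(1-t)^{d+1-i}$. The inequality is known for $\ell=1$, and for all $\ell$ when the vertex links have the weak Lefschetz property over $\F$ \cite{Mu,MN}. The Lefschetz theorems of \cite{Ad,PP,APP} therefore give it in characteristic two.

The same theorems settle two old problems on $k$-complexes $K$ in $2k$-manifolds. One is the Gr\"unbaum--Kalai--Sarkaria conjecture that $f_k(K)\le (k+2)f_{k-1}(K)$ if $K$ embeds in $S^{2k}$. The other is K\"uhnel's conjecture \cite{Ku} that $\binom{n-k-2}{k+1}\le\binom{2k+1}{k+1}\beta_k(M)$ if the complete $k$-complex on $n$ vertices embeds in $M$. See \cite{Ad} and \cite[Appendix D]{AH}.

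These results are available when the links are spheres modulo two, and they do not extend to all homology manifolds. Van Kampen's embedding obstruction has order two. Exploiting this, Adiprasito and Hakavuori \cite[Appendix B]{AH} put the complete $3$-complex on nine vertices into a rational homology $6$-sphere. So K\"uhnel's inequality and the weak Lefschetz property both fail over $\Q$ in dimension six. In dimension two every homology manifold is a surface. Between the two lies dimension four, which is also the dimension of the vertex links in the first unsettled case ($\ell=2$, $d=5$) of (\ref{glbc}). Our main result is that here the inequalities survive.

Recall that a graph on $n\ge5$ vertices is \emph{generically rigid in $\R^4$} if its rigidity matrix at a generic configuration in $\R^4$ has rank $4n-10$. Complete graphs have this property.

\begin{Theorem}\label{main}
Let $M$ be a closed homology $4$-manifold. Let $K$ be a $2$-dimensional simplicial complex on $n$ vertices which embeds piecewise linearly in $M$.
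\begin{enumerate}
\item[(a)] $f_2(K)<4f_1(K)+10\beta_2(M)$.
\item[(b)] If $M$ is orientable, $n\ge5$, and the graph of $K$ is generically rigid in $\R^4$, then
$$f_2(K)\le 4f_1(K)-10n+20+10\beta_2(M).$$
\item[(c)] If $M$ is orientable and $n\ge5$, then
$$f_2(K)\le 4\tbinom n2-10n+20+10\beta_2(M).$$
\end{enumerate}
\end{Theorem}

These bounds are sharp. By the Dehn--Sommerville relation $f_2=4f_1-10f_0+10\chi$, the bound in (b) is attained by the $2$-skeleton of $M$ whenever $\beta_1(M)=0$. The $2$-skeleta of cyclic $5$-polytopes attain (c), and show that the constant $4$ in (a) is optimal. For $M=S^4$ we obtain a new proof of the Gr\"unbaum--Kalai--Sarkaria inequality in $\R^4$.

\begin{Corollary}\label{kuhnel}
If the complete $2$-complex on $n\ge5$ vertices embeds piecewise linearly in a closed homology $4$-manifold $M$, orientable or not, then
$$\binom{n-4}{3}\le 10\beta_2(M).$$
In particular, no rational homology $4$-sphere contains the complete $2$-complex on seven vertices.
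\end{Corollary}

To our knowledge, even the last sentence is new. The nine-vertex complex projective plane attains equality.

A subpolyhedron $M$ of $\R^N$ is \emph{$\F$-tight} if $H_*(M\cap h;\F)\to H_*(M;\F)$ is injective for every closed half-space $h$. K\"uhnel's motivation was the following bound on the codimension of tight embeddings.

\begin{Corollary}\label{tight}
Let $M$ be a closed $\F$-homology $4$-manifold with $\beta_1(M;\F)=0$. If $M$ has an $\F$-tight piecewise linear embedding in $\R^N$ whose image lies in no hyperplane, then $\binom{N-3}{3}\le10\beta_2(M;\Q)$.
\end{Corollary}

Passing to links, we get a statement in all higher dimensions.

\begin{Corollary}\label{codim}
Let $K$ be a pure $(d-2)$-dimensional subcomplex of a closed homology $d$-manifold, $d\ge5$. Then $(d-1)f_{d-2}(K)<12f_{d-3}(K)$. Hence some $(d-3)$-face of $K$ lies in at most eleven facets of $K$.
\end{Corollary}

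This restricts the face numbers of the manifold itself. Following Kalai, put
$$h''_j=h_j(M)-\binom{d+1}{j}\sum_{i=1}^{j-1}(-1)^{j-1-i}\beta_i(M;\F),\qquad 1\le j\le d.$$
The case $\ell=2$ of (\ref{glbc}) would give $h''_2\le h''_3$.

\begin{Theorem}\label{eight}
Let $\F$ be any field, and let $M$ be a closed $\F$-orientable $\F$-homology manifold of dimension $d\ge5$. Then $h''_2\le 8h''_3$. In particular, $h_2\le8h_3$ for every homology sphere of dimension at least five.
\end{Theorem}

No such bound follows from the Gorenstein property alone. Indeed, for $s\ge6$, the trivial extension of $\F[x_1,\dots,x_N]/(x_1,\dots,x_N)^{s}$ by its canonical module is Gorenstein of socle degree $s$, and $h_3/h_2\to0$ as $N\to\infty$.

Here is the idea of the proof of Theorem \ref{main}. A generic simplexwise linear map $M\to\R^4$ gives the edges lengths for which the signed angle defect at every triangle is zero. Vary the lengths over $\C$, keeping the edges of $K$ fixed and allowing defects only at the triangles of $K$. If $K$ violates the theorem, a dimension count produces an algebraic curve of such metrics along which some defect varies. The Schl\"afli formula, together with the rational independence of the areas of the triangles, shows that there is no such curve.

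The signed angle defects, and the linear complex formed by their differentials, were studied by Korepanov \cite{Ko} in connection with invariants of four-manifolds. The use of the Schl\"afli formula on a complexified variety of configurations is modelled on the proof by Gaifullin and Ignashchenko \cite{GI} that flexible polyhedra have constant Dehn invariant. Embedding obstructions in dimension four beyond van Kampen's, of a different kind, appear in \cite{FKT,AN}.

We do not prove (\ref{glbc}) for $\ell=2$ over an arbitrary field; Theorem \ref{eight} is as far as we get. The dimension count yields inequalities, but not the non-degeneracy of any linear map. So the following remains open.

\medskip
\noindent{\bf Question:} Does every $\F$-homology $4$-sphere have the weak Lefschetz property over an infinite extension of $\F$?

\section{Proofs}

Let $\F[M]$ be the face ring of $M$, and write $x_\sigma=\prod_{v\in\sigma}x_v$. Let $\Theta$ be the span of a linear system of parameters, and put $A=\F[M]/(\Theta)$. For $\theta=\sum_v\theta(v)x_v\in\Theta$ and a face $\sigma$, the relation $\theta x_\sigma=0$ in $A$ reads
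\begin{equation}\label{rel}
\sum_{v\in\sigma}\theta(v)\,x_vx_\sigma+\sum_{w\in\lk\sigma}\theta(w)\,x_{\sigma\cup w}=0.
\end{equation}
The values of $\theta$ on $\sigma$ can be prescribed freely. Hence every $x_vx_\sigma$ is a linear combination of the $x_{\sigma\cup w}$, and $A$ is spanned by the squarefree monomials. We need the following theorem of Novik and Swartz \cite{NS}. For spheres it is the familiar fact that $A$ is Gorenstein.

\begin{Theorem}\label{ns}
Let $\F$ be infinite, and let $M$ be a closed $\F$-orientable $\F$-homology $d$-manifold. Then $\dim A_{d+1}=1$. For $1\le j\le d$, the subspace $S_j=\{u\in A_j:uA_{d+1-j}=0\}$ has dimension $\binom{d+1}{j}\tilde\beta_{j-1}(M;\F)$, and $\dim A_j/S_j=h''_j$.
\end{Theorem}

Up to and including Proposition \ref{key}, $M$ is a closed homology $4$-manifold with a fixed orientation. Its sets of vertices, edges and triangles are $V$, $E$ and $T$. The link of a triangle is a cycle, and the link of an edge is a triangulated $2$-sphere.

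\begin{Lemma}\label{generic}
There is a map $p:V\to\R^4$, with algebraically independent coordinates, such that the areas $a_\tau$ of the triangles $p(\tau)$, $\tau\in T$, are linearly independent over $\Q$.
\end{Lemma}

{\bf Proof:} Take integers $n_\tau$, not all zero. The function $F(p)=\sum n_\tau a_\tau(p)$ is continuous. It is real analytic on the set of configurations with no three points collinear. This set is open, dense and connected, since its complement has codimension three.

Let $n_\tau\neq0$. Start from a configuration of distinct points in which $\tau$ is the only collinear triple, and move one vertex of $\tau$ a signed distance $t$ perpendicularly off the line. Then $a_\tau$ is a positive multiple of $|t|$, while the other areas are smooth at $t=0$. So $F$ is not identically zero, and its zero set has measure zero. There are only countably many such $F$, so almost every $p$ will do. \hfill$\Box$

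\medskip
Fix such a $p$. We work over $\R$, and take for $\Theta$ the space of affine functions $\theta$ on $\R^4$, with $\theta(v)=\theta(p_v)$. For $\sigma\subseteq V$, let $N_\sigma\subseteq\Theta$ consist of the functions vanishing on $\sigma$. Thus $\dim N_v=4$ for a vertex $v$, and $\dim N_e=3$ for an edge $e$.

For a facet $\sigma$, let $\varepsilon_\sigma=\pm1$ according as $p$ preserves or reverses its orientation. The relations (\ref{rel}) at the tetrahedra show that $\varepsilon_\sigma\vol(p(\sigma))\,x_\sigma$ does not depend on $\sigma$. So there is an isomorphism $\deg:A_5\to\R$ with
$$\deg x_\sigma=\frac{\varepsilon_\sigma}{24\vol (p(\sigma))}.$$
Let $[\tau]$, $\tau\in T$, be the standard basis of $\R^T$, and define
$$\delta:\bigoplus_{e\in E}N_e\to\R^T,\qquad \delta(\theta)=\sum_{w\in\lk e}\theta(w)[e\cup w]\quad\text{for }\theta\in N_e.$$
The next lemma is a case of Lee's description of stresses \cite{Le}. We include the short proof.

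\begin{Lemma}\label{lee}
The map $[\tau]\mapsto x_\tau$ induces an isomorphism $\coker\delta\cong A_3$.
\end{Lemma}

{\bf Proof:} By (\ref{rel}), the map is well defined and onto. It suffices to extend any functional $\Omega$ on $\R^T$ which kills the image of $\delta$ to a functional on $\R[M]_3$ which kills $\Theta\,\R[M]_2$.

For an edge $vw$, define $\Omega(x_v^2x_w)$ and $\Omega(x_vx_w^2)$ by requiring $\Omega(\theta x_vx_w)=0$ for all $\theta\in\Theta$. This is possible because the requirement already holds for $\theta\in N_{vw}$. Put $\theta_0=\sum_w x_w\in\Theta$, and define $\Omega(x_v^3)$ by $\Omega(\theta_0x_v^2)=0$.

Let $\theta\in N_v$. Expanding $\theta$ gives $\Omega(x_v\theta\theta_0)=0$. Expanding $\theta_0$ instead gives $\Omega(x_v\theta\theta_0)=\Omega(\theta x_v^2)$. Since $\Theta=N_v\oplus\R\theta_0$, we are done. \hfill$\Box$

\medskip
We now introduce the metrics. Let $y^0\in\R^E$ be the vector of squared edge lengths of $p$. For real $y$ near $y^0$, each face $\rho$ is a Euclidean simplex, with a volume $s_\rho(y)$. The square $s_\rho^2$ is a polynomial $D_\rho(y)$, a multiple of the Cayley--Menger determinant. Let $\alpha_{\sigma,\tau}(y)\in(0,\pi)$ be the dihedral angle of the facet $\sigma$ at the triangle $\tau$.

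\begin{Definition}
The angle defect at $\tau\in T$ is the function
$$\omega_\tau(y)=\sum_{\sigma\supset\tau}\varepsilon_\sigma\bigl(\alpha_{\sigma,\tau}(y)-\alpha_{\sigma,\tau}(y^0)\bigr).$$
\end{Definition}

Suppose that the restriction of $y$ to the closed star of $\tau$ comes from a configuration in $\R^4$ near $p$. Project the link of $\tau$ to the plane orthogonal to $\tau$. Then $\sum_\sigma\varepsilon_\sigma\alpha_{\sigma,\tau}(y)$ is $2\pi$ times the winding number of the projected cycle about the image of $\tau$. By continuity,
\begin{equation}\label{flat}
\omega_\tau(y)=0\quad\text{for all such }y.
\end{equation}

The Schl\"afli formula (see \cite{Mi}) says that $\sum_{\tau\subset\sigma}s_\tau\,d\alpha_{\sigma,\tau}=0$ for a varying Euclidean $4$-simplex $\sigma$. Adding these identities with the signs $\varepsilon_\sigma$, we get
\begin{equation}\label{schl}
\sum_{\tau\in T}s_\tau\,d\omega_\tau=0.
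\end{equation}

Call a vector $\eta\in\R^E$ a \emph{vertex motion} if $\eta_{vw}=2\langle p_v-p_w,q_v-q_w\rangle$ for some $q:V\to\R^4$. For any $\eta\in\R^E$, put $u(\eta)=\sum_e\eta_ex_e\in A_2$.

\begin{Lemma}\label{deriv}
The differential of $\omega_\tau$ at $y^0$ is given by $d\omega_\tau(\eta)=a_\tau\deg(u(\eta)x_\tau)$. Consequently, $d\omega:\R^E\to\R^T$ has rank $\dim A_3-10\beta_2(M)$.
\end{Lemma}

{\bf Proof:} Both sides vanish on vertex motions. For the left side this follows from (\ref{flat}). For the right side, note that a vertex motion has $u(\eta)=\sum_v x_v\theta_v=0$, where $\theta_v(z)=2\langle p_v-z,q_v\rangle$.

Both sides depend only on the values of $\eta$ on the closed star of $\tau$. By subtracting a vertex motion, we can make $\eta$ vanish first on the edges of $\tau$, and then on the three edges joining each vertex of $\lk\tau$ to $\tau$. So it suffices to treat the unit vector $\eta$ at an edge $vw$ of $\lk\tau$.

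In this case only the angle $\alpha=\alpha_{\sigma,\tau}$ of $\sigma=\tau\cup vw$ varies. Let $b_v$ and $b_w$ be the distances of $p_v$ and $p_w$ from the plane of $\tau$. Then $y_{vw}=\text{const}-2b_vb_w\cos\alpha$, and $12\vol(p(\sigma))=a_\tau b_vb_w\sin\alpha$. Hence
$$d\omega_\tau(\eta)=\frac{\varepsilon_\sigma}{2b_vb_w\sin\alpha}=\frac{\varepsilon_\sigma a_\tau}{24\vol(p(\sigma))}=a_\tau\deg (x_vx_wx_\tau).$$
Thus the rank of $d\omega$ is that of the pairing $A_2\times A_3\to A_5$, which is given by Theorem \ref{ns}. \hfill$\Box$

\medskip
Let $\mathcal O$ be the local ring of germs of holomorphic functions on $\C^E$ at $y^0$, with maximal ideal $\m$. The real analytic functions $\varphi_\tau=\omega_\tau/a_\tau$ extend to elements of $\m$. By Lemma \ref{deriv}, their differentials satisfy the relations given by $\delta$. The next lemma is a non-linear form of these relations.

\begin{Lemma}\label{bianchi}
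Let $e\in E$, and let $J_e\subseteq\mathcal O$ be the ideal generated by the $\varphi_\tau$ with $\tau\supset e$. Then $\sum_{w\in\lk e}\theta(w)\varphi_{e\cup w}\in\m J_e$ for every $\theta\in N_e$.
\end{Lemma}

{\bf Proof:} Let $\lk e$ have $k$ vertices. We first show that the $k$ differentials $d\varphi_{e\cup w}$ span a space of dimension at least $k-3$. Suppose that $\sum_w c_w\,d\varphi_{e\cup w}=0$. Let $vv'w$ and $vv'w'$ be adjacent triangles of $\lk e$, and let $\theta\in N_e$ agree with $c$ at $v$, $v'$ and $w$. Evaluate on the unit vector at $vv'$. By Lemma \ref{deriv},
$$0=\deg\Bigl(x_vx_{v'}x_e\bigl(\textstyle\sum_zc_zx_z-\theta\bigr)\Bigr)=\bigl(c_{w'}-\theta(w')\bigr)\deg (x_ex_vx_{v'}x_{w'}).$$
So $\theta$ agrees with $c$ at $w'$ as well. The dual graph of $\lk e$ is connected, so $c$ is the restriction of a single $\theta\in N_e$. Thus the relations form a space of dimension at most three, as claimed.

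Next, the closed star of $e$ has $1+2k+(3k-6)=5k-5$ edges. Order the vertices of $\lk e$ so that the first three span a triangle of $\lk e$, and each later one spans a triangle of $\lk e$ with two earlier ones. The star then contains a $4$-simplex to which $k-3$ vertices are attached in turn, each by four edges. So its rigidity matrix at $p$ has rank at least $10+4(k-3)=(5k-5)-(k-3)$.

Consider the polynomial map to $\C^E$ whose arguments are positions in $\C^4$ for the vertices of the star, together with arbitrary squared lengths for the edges outside the star. At the point given by $p$, its differential has a cokernel of dimension at most $k-3$. Restricting the map to a suitable affine subspace, we find in its image a smooth germ $Y$ through $y^0$ of codimension exactly $k-3$. By (\ref{flat}) and analytic continuation, every $\varphi_{e\cup w}$ vanishes on $Y$.

Let $I$ be the ideal of $Y$, so that $J_e\subseteq I$. Since $Y$ is smooth, taking differentials identifies $I/\m I$ with the conormal space of $Y$, which has dimension $k-3$. By the first paragraph, $J_e+\m I=I$. Nakayama's lemma gives $J_e=I$. Finally, the sum in the statement lies in $I$, and its differential is zero by (\ref{rel}) and Lemma \ref{deriv}. So it lies in $\m I=\m J_e$. \hfill$\Box$

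\medskip
Now let $K$ be a subcomplex of $M$. Let $E'$ and $T'$ be the sets of edges and triangles of $M$ that are not in $K$. Let $Z$ be the germ at $y^0$ of the complex analytic set
$$\{y:\ y_e=y^0_e\ \text{ for all edges } e\in K,\quad \omega_\tau(y)=0\ \text{ for all }\tau\in T'\}.$$

\begin{Lemma}\label{residue}
All the functions $\omega_\tau$, $\tau\in T$, vanish on $Z$.
\end{Lemma}

{\bf Proof:} We first make the situation algebraic. Adjoin to the coordinates $y_e$ an invertible coordinate $s_\rho$ for each face $\rho$ of dimension at least two, subject to $s_\rho^2=D_\rho(y)$. The resulting variety is an unramified cover of a Zariski open subset of $\C^E$, so it is smooth. Let $o$ be its point over $y^0$ at which the $s_\rho$ are the actual volumes. Let $X$ be the connected component of $o$, and identify a neighbourhood of $o$ in $X$ with a neighbourhood of $y^0$ in $\C^E$.

Let $\rho$ and $\rho'$ be the two tetrahedra between a triangle $\tau$ and a facet $\sigma$. Then
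$$\cos\alpha_{\sigma,\tau}=\frac{P(y)}{s_\rho s_{\rho'}},\qquad \sin\alpha_{\sigma,\tau}=\frac{4s_\sigma s_\tau}{3s_\rho s_{\rho'}},$$
where the polynomial $P$ is a multiple of a minor of the Gram matrix of $\sigma$. So $e^{\pm i\alpha_{\sigma,\tau}}$ extend to mutually inverse regular functions on $X$. Therefore $z_\tau=e^{i\omega_\tau}$ extends to an invertible regular function on $X$, with $z_\tau(o)=1$. By analytic continuation, (\ref{schl}) gives
$$\sum_{\tau\in T}s_\tau\frac{dz_\tau}{z_\tau}=0\quad\text{on }X.$$

Now $Z$ is the germ at $o$ of the closed algebraic subset of $X$ defined by $y_e=y_e^0$ $(e\in K)$ and $z_\tau=1$ $(\tau\in T')$. Let $Z_0$ be an irreducible component of this subset through $o$. It suffices to show that each $z_\tau$ is constant on $Z_0$, and hence to show that it is constant on every irreducible algebraic curve in $Z_0$.

For a triangle $\tau\in K$, the function $s_\tau^2$ is constant on $Z_0$. So $s_\tau=a_\tau$ on $Z_0$. On the smooth projective model of any such curve, we therefore have
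$$\sum_{\tau\in T\setminus T'}a_\tau\frac{dz_\tau}{z_\tau}=0.$$
Taking the residue at a point $\xi$ gives $\sum_\tau a_\tau\operatorname{ord}_\xi(z_\tau)=0$. The orders are integers, so by Lemma \ref{generic} they all vanish. Thus $z_\tau$ has no zeros or poles on a projective curve, and it is constant. \hfill$\Box$

\begin{Definition}
Let $G$ be a graph whose vertices belong to $V$. Let $r(G)$ be the rank of its rigidity matrix at $p$. Regard the elements of $\Lambda^2\Theta$ as alternating forms on $\R^5=\Theta^*$, and let $\hat p_v\in\R^5$ be evaluation at $p_v$. Let $r'(G)$ be the rank of the map
$$\delta^0_G:\bigoplus_{v\in G}\Lambda^2N_v\to\bigoplus_{vw\in G}N_{vw},\qquad (\gamma_v)_v\mapsto\bigl(\gamma_v(\hat p_w,\cdot)+\gamma_w(\hat p_v,\cdot)\bigr)_{vw}.$$
Put $\Phi(G)=4f_1(G)-r(G)-r'(G)$.
\end{Definition}

Write $\delta^0$ for this map when $G$ is the graph of $M$. Then $\delta\delta^0=0$, because the coefficient of $[vww']$ in $\delta\delta^0(\gamma_v)$ is $\gamma_v(\hat p_w,\hat p_{w'})+\gamma_v(\hat p_{w'},\hat p_w)=0$.

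\begin{Proposition}\label{key}
If $K$ is a subcomplex of $M$ with graph $G$, then $f_2(K)\le\Phi(G)+10\beta_2(M)$.
\end{Proposition}

{\bf Proof:} Every triangle containing an edge of $E'$ belongs to $T'$. So $\delta$ restricts to a map $\bigoplus_{e\in E'}N_e\to\R^{T'}$. Let $C$ be the cokernel of this restriction. Let $t$ be the rank of $d\omega:\R^E\to\R^T$ on the subspace $\R^{E'}$. We claim that
\begin{equation}\label{count}
t\le\dim C.
\end{equation}

Let $J\subseteq\mathcal O$ be generated by the $\varphi_\tau$ with $\tau\in T'$. It contains $J_e$ for every $e\in E'$. By Lemma \ref{bianchi}, $[\tau]\mapsto\varphi_\tau$ defines a surjection $C\otimes\C\to J/\m J$. By Nakayama's lemma, $J$ is generated by at most $\dim C$ elements. The germ $Z$ is cut out by $J$ in the affine space $y^0+\C^{E'}$. So Krull's height theorem gives
$$\dim Z\ge\#E'-\dim C.$$
On the other hand, some $t$ of the functions $\omega_\tau$, $\tau\in T$, have independent differentials on this affine space. By Lemma \ref{residue} they vanish on $Z$. Hence $\dim Z\le\#E'-t$. This proves (\ref{count}).

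It remains to estimate the two sides of (\ref{count}). The map $d\omega$ kills the vertex motions. Together with $\R^{E'}$, these span a subspace of codimension $f_1(G)-r(G)$ in $\R^E$. So Lemma \ref{deriv} gives
\begin{equation}\label{low}
t\ge\dim A_3-10\beta_2(M)-f_1(G)+r(G).
\end{equation}

Let $\delta_K:\bigoplus_{e\in K}N_e\to\R^{T\setminus T'}$ be the map induced by $\delta$ on the quotients. The snake lemma and Lemma \ref{lee} give an exact sequence
$$\ker\delta_K\to C\to A_3\to\coker\delta_K\to0.$$
Every element of the image of $\delta^0_G$ lifts to an element of the image of $\delta^0$, which $\delta$ kills. So the image of $\delta_G^0$ lies in $\ker\delta_K$ and is sent to zero in $C$. Also, $\dim\ker\delta_K-\dim\coker\delta_K=3f_1(G)-f_2(K)$. Therefore
\begin{equation}\label{up}
\dim C\le\dim A_3+3f_1(G)-f_2(K)-r'(G).
\end{equation}
Combining (\ref{count}), (\ref{low}) and (\ref{up}) proves the proposition. \hfill$\Box$

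\begin{Lemma}\label{phi}
The function $\Phi$ is additive over vertex-disjoint unions, and it does not decrease when an edge is added. If $G$ has $n\ge5$ vertices and is generically rigid in $\R^4$, then $\Phi(G)=4f_1(G)-10n+20$.
\end{Lemma}

{\bf Proof:} Additivity is clear. A new edge raises $r$ by at most $1$ and $r'$ by at most $3$, so it does not lower $\Phi$.

Let $G$ be generically rigid, so that $r(G)=4n-10$. We must show that $\dim\ker\delta^0_G=10$, for then $r'(G)=6n-10$.

Writing $\theta_v(z)=\langle q_v,z-p_v\rangle$, we identify the infinitesimal flexes $q$ of $G$ with the families $\theta_v\in N_v$ such that $\theta_v(w)+\theta_w(v)=0$ on every edge $vw$. Each $\psi\in\Lambda^2\Theta$ gives such a family, namely $\theta_v=\psi(\hat p_v,\cdot)$. The family determines $\psi$, since the $\hat p_v$ span $\R^5$. As $\dim\Lambda^2\Theta=10$, rigidity says that there are no other flexes.

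Now let $(\gamma_v)\in\ker\delta^0_G$. For each $z\in\R^5$, the family $\gamma_v(\cdot,z)$ is a flex. So there is a unique $\psi_z\in\Lambda^2\Theta$ with $\gamma_v(z',z)=\psi_z(\hat p_v,z')$ for all $v$ and $z'$. The form $\Psi(z'',z',z)=\psi_z(z'',z')$ is trilinear, and alternating in its first two arguments. It is alternating in the last two when $z''=\hat p_v$, and hence for all $z''$. Thus $\Psi\in\Lambda^3\Theta$ and $\gamma_v=\Psi(\hat p_v,\cdot,\cdot)$. Conversely, this formula embeds $\Lambda^3\Theta$ in $\ker\delta^0_G$. So the kernel has dimension $\binom53=10$. \hfill$\Box$

\medskip
To pass from subcomplexes to piecewise linear embeddings, we adapt the edge contraction argument of Adiprasito and Pat\'akov\'a \cite{AP}.

\begin{Lemma}\label{pl}
If $K$ embeds piecewise linearly in a closed homology $4$-manifold $M$, then $K$ is a subcomplex of a closed homology $4$-manifold with the same Betti numbers as $M$.
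\end{Lemma}

{\bf Proof:} Any subdivision of $K$ is refined by an iterated stellar subdivision of $K$, and any subdivision of a subcomplex extends to the whole complex \cite[Chapter 1]{Ze}. So an iterated stellar subdivision of $K$ is a subcomplex of a subdivision of $M$. By induction, we may assume that $M$ contains the complex $K'$ obtained from $K$ by a single stellar subdivision, at a face $\tau$ of positive dimension. Let $b$ be the new vertex, and fix $a\in\tau$.

Subdivide $M$ stellarly at all faces outside $K'$, in order of decreasing dimension, and then do so again. After the first round, $K'$ is an induced subcomplex. After the second, for every non-empty face $\rho$ disjoint from $K'$, the faces $\sigma\in K'$ with $\sigma\cup\rho\in M$ are the faces of a single simplex.

It follows that, whenever $\gamma\cup a$ and $\gamma\cup b$ are faces of $M$, so is $\gamma\cup ab$. If $\gamma$ has a vertex outside $K'$, this is the property just stated. Otherwise it follows from the definition of a stellar subdivision.

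Let $M^*$ be the image of $M$ under the simplicial map $\pi$ that sends $b$ to $a$ and fixes the other vertices. Then $\pi(K')=K$. By the previous paragraph, every fibre of $\pi$ is a point or a segment. By the Vietoris--Begle theorem, $\pi$ induces an isomorphism in homology. By the same theorem and duality in $M$, for every point $\xi$ of $M^*$,
$$H_i(M^*,M^*\setminus \xi)\cong H_i(M,M\setminus\pi^{-1}(\xi))\cong H^{4-i}(\pi^{-1}(\xi)).$$
So $M^*$ is a closed homology $4$-manifold. \hfill$\Box$

\medskip
If $M$ is not orientable, let $\tilde M$ be its orientation double cover. This is an orientable closed homology $4$-manifold. Its homology is the direct sum of the homology of $M$ with constant coefficients and with orientation-twisted coefficients. So Poincar\'e duality gives $\beta_2(\tilde M)=2\beta_2(M)$.

\medskip
{\bf Proof of Theorem \ref{main}:} By Lemma \ref{pl}, we may assume that $K$ is a subcomplex of $M$. Let $G$ be its graph.

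Suppose that $M$ is orientable. Since $G$ has an edge, $\Phi(G)<4f_1(K)$, and (a) follows from Proposition \ref{key}. Part (b) follows from Proposition \ref{key} and Lemma \ref{phi}. By the same lemma, $\Phi(G)$ is at most the value $4\binom n2-10n+20$ which $\Phi$ takes on the complete graph with the same vertices. This gives (c).

If $M$ is not orientable, apply (a) to the preimage of $K$ in $\tilde M$, and divide by two. \hfill$\Box$

\medskip
{\bf Proof of Corollary \ref{kuhnel}:} We have $\binom n3-4\binom n2+10n-20=\binom{n-4}{3}$. So the orientable case is Theorem \ref{main}(c).

In the non-orientable case, we may again assume that the complete $2$-complex $K$ is a subcomplex of $M$. It is simply connected, so its preimage in $\tilde M$ consists of two disjoint copies of $K$. Proposition \ref{key} and Lemma \ref{phi} give $2\binom{n-4}{3}\le10\beta_2(\tilde M)=20\beta_2(M)$. \hfill$\Box$

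\medskip
{\bf Proof of Corollary \ref{tight}:} The reduction to Corollary \ref{kuhnel} is K\"uhnel's \cite{Ku}. Let $P$ be the convex hull of $M$; it is an $N$-polytope. For each proper face $Q$ of $P$, the set $M\cap Q$ is the intersection of $M$ with a closed half-space. By tightness it is connected and has $H_1(M\cap Q;\F)=0$.

Since $M$ contains the vertices of $P$, connectedness shows that it contains the edges of $P$. The vanishing of $H_1$ then shows that it contains the $2$-faces. By Gr\"unbaum's refinement theorem \cite[Section 11.1]{Gr}, the $2$-skeleton of $P$ contains a subdivision of the complete $2$-complex on $N+1$ vertices. Now apply Corollary \ref{kuhnel}. \hfill$\Box$

\medskip
{\bf Proof of Corollary \ref{codim}:} Let $\rho$ be a face of $K$ with $d-4$ vertices. Its link in the manifold is a homology $4$-sphere, and its link in $K$ is a $2$-dimensional subcomplex of this sphere. By Theorem \ref{main}(a), $f_2(\lk_K\rho)<4f_1(\lk_K\rho)$. Summing over $\rho$ gives
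$$\binom{d-1}{3}f_{d-2}(K)<4\binom{d-2}{2}f_{d-3}(K),$$
which is the stated inequality. Each facet of $K$ has $d-1$ faces of dimension $d-3$, so these faces lie in fewer than twelve facets on average. \hfill$\Box$

\medskip
{\bf Proof of Theorem \ref{eight}:} We may assume that $\F$ is infinite. Choose $\Theta$ so that its elements take arbitrary values on any $d+1$ vertices. Let $\bar A=A/\bigoplus_j S_j$, in the notation of Theorem \ref{ns}. This is a Poincar\'e duality algebra with top degree $d+1$. Hence $\dim\bar A_2=h''_2$ and $\dim\bar A_{d-2}=h''_3$.

We construct a decreasing chain of subspaces, starting from $U_0=\bar A_2$. Suppose that $U_{i-1}\neq0$. Let $K_i$ be the complex generated by the $(d-2)$-faces $\tau$ with $x_\tau U_{i-1}\ne0$. Such faces exist by duality. By Corollary \ref{codim}, $K_i$ has a $(d-3)$-face $\sigma_i$ whose link in $K_i$ is a set $L$ of at most eleven vertices. Put
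$$U_i=\{u\in U_{i-1}:x_{\sigma_i}u=0\}.$$
Then $U_i\ne U_{i-1}$.

By duality and (\ref{rel}), for $u\in U_{i-1}$ the element $x_{\sigma_i}u$ is determined by the products $c_w=x_wx_{\sigma_i}u\in\bar A_{d+1}\cong\F$, $w\in L$. These satisfy $\sum_{w\in L}\theta(w)c_w=0$ for every $\theta\in\Theta$ vanishing on $\sigma_i$. By the choice of $\Theta$, this system of equations has rank $\min(3,\#L)$. Hence $\dim U_{i-1}/U_i\le8$.

So the chain reaches zero after some number $k\ge h''_2/8$ of steps. The monomial $x_{\sigma_i}$ does not annihilate $U_{i-1}$, whereas $x_{\sigma_1},\dots,x_{\sigma_{i-1}}$ all do. Therefore $x_{\sigma_1},\dots,x_{\sigma_k}$ are linearly independent in $\bar A_{d-2}$. Thus $h''_3\ge k\ge h''_2/8$. \hfill$\Box$

\end{document}
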